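\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\newtheorem*{assumptions}{Assumptions}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\bP{{\mathbb P}}
\def\bE{{\mathbb E}}
\def\ee{\mathrm{e}}
\def\eps{\varepsilon}
\def\bW{\overline{W}}
\def\cPhi{\check{\Phi}}
\def\cH{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Var}{Var}

\title[Recurrence in planar Dirichlet environment]{Recurrence of random walks in symmetric Dirichlet environment on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random walk in random environment, Dirichlet distributions, reinforced random walk, recurrence, log-concavity, Harnack inequality}
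\subjclass[2020]{primary 60K37; secondary 60K35, 60E15}

\begin{document}

\maketitle

{\footnotesize \noindent{\slshape\bfseries Abstract.} We consider random walks in i.i.d.\ Dirichlet environment, or equivalently random walks with linear reinforcement on oriented edges. They are known to be transient in dimension at least three, and in every dimension when the weights are not symmetric. We settle the remaining case: on $\Z^2$, the walk is recurrent for all symmetric weights, however small or anisotropic. The proof rests on a log-concave representation of the Dirichlet environment, which gives sharp concentration of effective conductances despite the lack of reversibility.}

\bigskip

\section{Introduction}

Random walks in a one-dimensional random environment are understood in great detail. Solomon \cite{solomon} found the recurrence criterion, and Kesten, Kozlov and Spitzer \cite{kks} the limit laws of the transient regime. Enriquez, Sabot, Tournier and Zindy \cite{estz} completed the identification of the stable limits, which are explicit for Beta environments. That analysis goes through the potential, hence through reversibility, which is lost in higher dimension. Dirichlet environments, the analogue on $\Z^d$ of Beta environments, retain a weak form of it: their law is invariant under time reversal. Their annealed law is also that of the walk with linear reinforcement on oriented edges \cite{es}. Using time reversal, Sabot \cite{sabot} proved transience for $d\geq3$, and Sabot and Tournier \cite{st} proved directional transience on $\Z^2$ for non-symmetric weights. The case of symmetric weights on $\Z^2$ was left open, see \cite[Section 5]{overview}. Two is the critical dimension for recurrence, and it is also predicted to be critical for the effect of the disorder \cite{dl,fisher}.

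This article proves recurrence in that case, with no condition on the size of the weights. We argue by contradiction and study the mean conductance $K_k$ of a box at scale $2^k$. The main new tool is a system of coordinates in which the Dirichlet environment is log-concave and conductances are convex. It follows that a conductance concentrates at least as well as a Gamma variable with the same mean. If the walk is transient, the conductances are large, and concentration combines with planarity to give a Harnack inequality at all large scales. Transience then forces $\sum_k1/K_k<\infty$. On the other hand, the growth of $K_k$ is driven by the fluctuations of the environment, which have variance $1/K_k$ up to a logarithm. These two facts are incompatible.

Several ingredients have a precedent. Lemma \ref{lem:reversal} is a form of the time reversal property of \cite{sabot,st}. The first change of variables in Proposition \ref{prop:concave} is modelled on the random Schr\"odinger representation of Sabot, Tarr\`es and Zeng \cite{stz}, of which Perrel and Sabot \cite{ps} gave a Dirichlet counterpart. Cholesky coordinates for the representation of \cite{stz} appear in Letac and Weso\l owski \cite{lw}. We borrow from Zerner and Merkl \cite{zm} the idea of comparing two disjoint paths in one environment with two independent paths. Finally, the construction of circuits follows the spirit of the Russo--Seymour--Welsh theory of percolation.

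The results are stated in Section \ref{sec:results}. Section \ref{sec:flux} defines fluxes and scales, and ends with a sketch of the proof, which also describes the remaining sections.

\section{Notations and main results}\label{sec:results}

Let $(\alpha_e)$ be positive weights indexed by the $2d$ unit vectors of $\Z^d$, with sum $\bar\alpha$. For each ordered pair $(x,y)$ of neighbours, let $W_{xy}$ be a Gamma variable with shape $\alpha_{xy}\defeq\alpha_{y-x}$ and scale $1$. These variables are independent, and we write $P$ and $E$ for their law and expectation. The Dirichlet environment is
\[
\omega_{xy}\defeq\frac{W_{xy}}{\beta_x},\qquad\text{where }\beta_x\defeq\sum_yW_{xy}.
\]
Let $P_{x,\omega}$ be the law of the Markov chain $(X_n)_{n\geq0}$ with transition probabilities $\omega$ started at $x$, and let $\bP_x\defeq E[P_{x,\omega}(\cdot)]$.

\begin{assumptions}\leavevmode
\begin{itemize}
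\item[({\it a})] $d=2$;
\item[({\it b})] $\alpha_e=\alpha_{-e}$ for every unit vector $e$.
\end{itemize}
\end{assumptions}

\begin{theorem}\label{thm:main}
Under assumptions ({\it a}) and ({\it b}), for $P$-almost every $\omega$, the Markov chain with transition probabilities $\omega$ is recurrent.
\end{theorem}

\begin{remarks}\leavevmode
\begin{itemize}
\item The horizontal and vertical weights may differ. They may also be so small that the time spent on a single edge has infinite annealed mean.
\item Perrel and Sabot \cite{ps} proved that, on $\Z^2$, recurrence rules out an absolutely continuous invariant probability for the environment seen from the particle. Theorem \ref{thm:main} makes this conclusion unconditional for symmetric weights.
\item The proof gives no rate of decay for the escape probability.
\end{itemize}
\end{remarks}

Under $\bP_0$, the walk leaves a site through an oriented edge chosen with probability proportional to its initial weight plus its number of past crossings \cite{es}. Together with \cite{solomon} for $d=1$, \cite{st} for $d=2$ and \cite{sabot} for $d\geq3$, the theorem gives the complete analogue of P\'olya's theorem for this process.

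\begin{corollary}
Let $d\geq1$ and let the weights be arbitrary. If $d\leq2$ and ({\it b}) holds, the oriented-edge reinforced random walk on $\Z^d$ a.s.\ visits every site infinitely often. In all other cases it a.s.\ visits every site finitely often.
\end{corollary}

From now on ({\it a}) and ({\it b}) are in force, so that $P$ is invariant under translations and under the reflections in both axes. The letters $c$ and $C$ denote positive constants that may vary from one occurrence to the next and never depend on the scale. Integer parts are omitted when they play no role.

\section{Notion of flux -- Proof sketch}\label{sec:flux}

\subsection{Excursions}

An \emph{excursion} of $V\subset\Z^2$ is a nearest-neighbour path $\gamma=(\gamma_0,\ldots,\gamma_n)$, $n\geq2$, whose two ends are outside $V$ and whose other sites are in $V$. We denote by $\check\gamma$ the reversed path, and set
\[
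W(\gamma)\defeq W_{\gamma_0\gamma_1}\prod_{i=1}^{n-1}\omega_{\gamma_i\gamma_{i+1}}.
\]
The \emph{flux} of a family $\Gamma$ of excursions is $W(\Gamma)\defeq\sum_{\gamma\in\Gamma}W(\gamma)$, and its mean is $\bW(\Gamma)\defeq E[W(\Gamma)]$. One should imagine that each $x\notin V$ emits walkers through the edge $(x,y)$ at rate $W_{xy}$, and that they are stopped when they leave $V$. In particular, the Markov property applies to fluxes.

A \emph{box} is a set $B=[-w,w]\times[-h,h]$. We write $\partial B$ for its boundary sites and $B^\circ$ for the others. If $S\subset B^\circ$ is not adjacent to $\partial B$, we denote by $\Phi(S,B)$ the flux of the excursions of $B^\circ\setminus S$ from $S$ to $\partial B$, and by $\cPhi(S,B)$ the flux of those from $\partial B$ to $S$. As $B$ increases to $\Z^2$, $\Phi(S,B)$ decreases to a limit $\Phi(S)$, the \emph{capacity} of $S$. The chain is transient if and only if $\Phi(\{0\})>0$.

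Harmonic and superharmonic functions always refer to $\omega$.

\subsection{The scales}

The walk a.s.\ leaves any horizontal strip. Otherwise it would visit infinitely many columns, and in each new column it has an annealed probability bounded below of exiting along that column. The same holds for vertical strips.

For $n\geq2$, a \emph{crossing} of height $n$ is an excursion of $\{0<x_2<n\}$ from row $0$ to row $n$. Let $\sigma_n$ be the mean flux of the crossings that start at the origin, and let $Q_n\defeq\bW/\sigma_n$ be the resulting probability on them. We define $\sigma'_n$ and $Q'_n$ in the same way for the horizontal crossings of $\{0<x_1<n\}$. Both sequences are positive and nonincreasing. Set
\[
\lambda(n)\defeq\sigma_n/n,\qquad\lambda'(n)\defeq\sigma'_n/n.
\]
We choose the shape of our boxes so that they conduct equally well in the two directions.

\begin{definition}
For $k\geq1$, let
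\begin{gather*}
h_k\defeq2^k,\qquad w_k\defeq\min\{n\geq2:\lambda'(n)\leq\lambda(h_k)\},\\
B_k\defeq[-w_k,w_k]\times[-h_k,h_k],\qquad K_k\defeq w_k\sigma_{h_k}=w_kh_k\lambda(h_k).
\end{gather*}
The scale $k$ is \emph{$A$-regular} if $\sigma_{h_j}\leq2^{A(k-j)}\sigma_{h_k}$ for all $1\leq j\leq k$.
\end{definition}

The sequence $w_k$ increases to infinity and, for large $k$,
\begin{equation}\label{eq:balance}
h_k\sigma'_{w_k}\leq K_k\leq2h_k\sigma'_{w_k-1}.
\end{equation}
An event depending on $k$ holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-C\ee^{-cK_k}$ for large $k$.

\subsection{Proof sketch}

Section \ref{sec:prelim} shows that fluxes are concentrated. Transience is a translation invariant event, so it has probability $0$ or $1$. \emph{From Section \ref{sec:capacity} on, we assume that the chain is a.s.\ transient.}

We first deduce that $K_k\to\infty$ (Section \ref{sec:capacity}). A shape of path that carries a fixed proportion of the mean flux at scale $k$ is then available everywhere in a typical environment. At regular scales, such shapes can be assembled into circuits, and this gives a Harnack inequality (Section \ref{sec:hitting}). The Harnack inequality makes the next scale regular, so it holds at all large scales. It implies that resistances add up, whence $\sum_k1/K_k<\infty$ (Section \ref{sec:allscales}).

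We then kill the walk at a small rate $\eps$ (Section \ref{sec:killed}). The derivative in $\eps$ of its diffusivity is bounded by twice the variance of its quenched mean displacement, which concentration controls. This says, roughly, that $\log K_k$ grows by at most $C(\log K_k)/K_k$ per scale. The contradiction is drawn in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

This section collects three facts that do not depend on transience.

\subsection{Time reversal and independence}

\begin{lemma}\label{lem:reversal}
For any $V$, the families $(W(\gamma))_\gamma$ and $(W(\check\gamma))_\gamma$, indexed by the excursions of $V$, have the same law.
\end{lemma}

\begin{proof}
Write $(a)_n\defeq a(a+1)\cdots(a+n-1)$. If $\gamma^1,\ldots,\gamma^m$ cross altogether $n_{xy}$ times the edge $(x,y)$ and visit $n_x$ times the site $x\in V$, then
\begin{equation}\label{eq:moments}
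E\Big[\prod_iW(\gamma^i)\Big]=\prod_{(x,y)}(\alpha_{xy})_{n_{xy}}\Big/\prod_{x\in V}(\bar\alpha)_{n_x}.
\end{equation}
By ({\it b}), this is unchanged when all the paths are reversed. Each $W(\gamma)$ is bounded by a Gamma variable, so the moments determine the law.
\end{proof}

Two paths with no common site have independent weights. Hence, if $\Gamma,\Gamma'$ are deterministic families with finite mean flux, and if $\Gamma_0\subset\Gamma$ and $\Gamma'_0\subset\Gamma'$ are random subfamilies such that no path of $\Gamma_0$ meets a path of $\Gamma'_0$, then
\begin{equation}\label{eq:disjoint}
\sum_{\substack{\gamma\in\Gamma,\ \gamma'\in\Gamma'\\ \gamma\cap\gamma'\neq\emptyset}}\bW(\gamma)\bW(\gamma')\leq\bW(\Gamma)\bW(\Gamma')-E[W(\Gamma_0)W(\Gamma'_0)].
\end{equation}

\subsection{Log-concavity and concentration}

We use Pr\'ekopa's theorem \cite{prekopa}: if $F$ is log-concave on $\R^m\times\R^n$, then $x\mapsto\int F(x,y)\dd y$ is log-concave.

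\begin{proposition}\label{prop:concave}
Let $S\subset V$ be finite. Let $\varphi$ be a real function on the excursions of $V$ that depends only on the first edge, the last edge, and the first and last sites visited in $S$, if any. Then
\[
Z(t)\defeq E\Big[\exp\Big(-\sum_\gamma(\ee^{t\varphi(\gamma)}-1)W(\gamma)\Big)\Big]
\]
is log-concave in $t$. Moreover, for any box $B$, the law of $\log\Phi(\{0\},B)$ is log-concave.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the set of oriented edges with at least one end in $V$. Given $y\in(0,\infty)^{\mathcal E}$, say that $\xi\in(0,\infty)^V$ is admissible if the matrix $(y_{xz}/\xi_x)_{x,z\in V}$ has spectral radius less than $1$. Define
\[
M\defeq\operatorname{diag}(\xi)-(y_{xz})_{x,z\in V},\qquad y(\gamma)\defeq\prod_{i=0}^{n-1}y_{\gamma_i\gamma_{i+1}}\Big/\prod_{i=1}^{n-1}\xi_{\gamma_i}.
\]
For each $x\in V$, choose an edge $e(x)$ starting at $x$, in such a way that following these edges always leads out of $V$. Let $\psi(y)\defeq\exp(-\sum_x(\log y_{e(x)})^2)$. We compute in two ways the integral, over all $y$ and all admissible $\xi$,
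\[
J(t)\defeq\int\exp\Big(-\sum_{x\in V}\xi_x-\sum_\gamma\ee^{t\varphi(\gamma)}y(\gamma)\Big)\,\psi(y)\,\frac{\dd\xi}{\det M}\prod_{e\in\mathcal E}y_e^{\alpha_e}\frac{\dd y_e}{y_e}.
\]

\emph{First coordinates.} For $v\in\R^V$, extended by $0$ outside $V$, put
\[
W_{xz}\defeq y_{xz}\ee^{v_z-v_x},\qquad\xi_x\defeq\sum_zW_{xz}.
\]
For fixed $y$, the map $v\mapsto\xi$ is a bijection onto the admissible vectors. Indeed, $(y_{xz}/\xi_x)$ is conjugate to the transition matrix of a chain that leaves $V$ a.s., and the inverse map is given by $\ee^v=M^{-1}(\sum_{z\notin V}y_{\cdot z})$. Its Jacobian matrix is conjugate to $-M$, so that $\dd\xi/\det M=\dd v$.

We have $y(\gamma)=W(\gamma)$ and, by ({\it b}), $\prod y_e^{\alpha_e}=\prod W_e^{\alpha_e}$. Since every walker leaves $V$, we also have $\sum_x\xi_x+\sum_\gamma W(\gamma)=\sum_{e\in\mathcal E}W_e$. Now replace $y$ by $W$ at fixed $v$. The variable $v$ only remains in $\psi$. The integral of $\psi$ in $v$ does not depend on $W$, because $v\mapsto(\log y_{e(x)})_x$ is affine with determinant $1$. Therefore $J(t)=J(0)Z(t)$, and $W$ has law $P$ under the normalized measure corresponding to $t=0$.

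\emph{Second coordinates.} Order $V$ so that the sites of $S$ come last. Let $G_{<x}$ and $G_{\leq x}$ be the inverses of the restrictions of $M$ to $\{z<x\}$ and $\{z\leq x\}$, extended by zero. The pivots of Gaussian elimination are
\[
d_x\defeq\xi_x-r_x,\qquad r_x\defeq\sum_{z,z'<x}y_{xz}G_{<x}(z,z')y_{z'x},
\]
and block inversion gives
\[
G_{\leq x}=G_{<x}+\frac1{d_x}\big(\delta_x+G_{<x}y_{\cdot x}\big)\otimes\big(\delta_x+y_{x\cdot}G_{<x}\big).
\]
This identity decomposes the sum over paths according to the visits to $x$. By induction, $\xi$ is admissible if and only if all the $d_x$ are positive. The map $\xi\mapsto d$ is triangular with unit diagonal and $\det M=\prod_xd_x$, so that $\dd\xi/\det M=\prod_x\dd\log d_x$.

The same induction shows that the entries of $G_{\leq x}$ are polynomials with nonnegative coefficients in the variables $y_e$ and $1/d_z$. Hence so are the $r_x$. Since $S$ comes last, so is the sum of $y(\gamma)$ over the excursions with given first and last edges and given first and last sites in $S$, or with no visit to $S$.

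Consequently $\sum_x\xi_x+\sum_\gamma\ee^{t\varphi(\gamma)}y(\gamma)$ is a finite sum of exponentials of linear forms in $(t,\log y,\log d)$, and is convex. In these coordinates the integrand is log-concave, and Pr\'ekopa's theorem gives the first claim.

For the second claim, take $V=B^\circ$, $S=\{0\}$ and $t=0$. Then $\Phi(\{0\},B)=1/M^{-1}(0,0)=d_0$, and $\log d_0$ is a coordinate.
\end{proof}

Since $(\log Z)''(0)\leq0$, we obtain
\begin{equation}\label{eq:var}
\Var\Big(\sum_\gamma\varphi(\gamma)W(\gamma)\Big)\leq\sum_\gamma\varphi(\gamma)^2\,\bW(\gamma).
\end{equation}
If $\varphi$ is the indicator function of $\Gamma$, the inequality $\log Z(t)\leq t(\log Z)'(0)$ reads $E[\ee^{-sW(\Gamma)}]\leq(1+s)^{-\bW(\Gamma)}$ for $s>-1$. Thus
\begin{equation}\label{eq:conc}
\begin{aligned}
P(W(\Gamma)\leq m/2)&\leq\ee^{-cm}&&\text{if }\bW(\Gamma)\geq m,\\
P(W(\Gamma)\geq2m)&\leq\ee^{-cm}&&\text{if }\bW(\Gamma)\leq m.
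\end{aligned}
\end{equation}
By exhaustion, \eqref{eq:var} and \eqref{eq:conc} extend to infinite $V$ when $\sum|\varphi|\bW<\infty$. We may also require the paths to stay in a given region, by shrinking $V$.

\subsection{Width of the crossings}

For a crossing that starts at the origin, let $\ext$ denote the maximum of $|x_1|$ along it.

\begin{lemma}\label{lem:ext}
For all $w,h\geq2$, the mean of $\ext$ under $Q_h$ is at most $2w(1+\lambda'(w)/\lambda(h))$. The same holds with the axes exchanged.
\end{lemma}

\begin{proof}
The sum $\sigma_h\sum_{a\geq w}Q_h(\max x_1\geq a)$ is the mean flux of the crossings that start at an abscissa at most $-w$ and reach column $0$. Stop them there and reverse them, as excursions of the half-strip $\{x_1<0,\ 0<x_2<h\}$. The resulting paths begin with a horizontal crossing of width $w$, from one of $h-1$ sites. By Lemma \ref{lem:reversal}, the sum is at most $h\sigma'_w$. The mean of $\max x_1$ is therefore at most $w+h\sigma'_w/\sigma_h$, and we conclude by symmetry.
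\end{proof}

In particular,
\begin{equation}\label{eq:ext}
Q_n(\ext>Lw_k)\leq4/L,\qquad2\leq n\leq h_k,\quad L>0.
\end{equation}

\section{Divergence of the capacities}\label{sec:capacity}

Recall that the chain is now assumed to be transient. Let $\Lambda_r\defeq[-r,r]^2$.

\begin{proposition}\label{prop:capacity}
We have $E[\Phi(\Lambda_r)]\to\infty$ as $r\to\infty$. Consequently $K_k\to\infty$ and $n(\sigma_n+\sigma'_n)\to\infty$.
\end{proposition}

\begin{proof}
Let $a(r,r')\defeq E[\Phi(\Lambda_r,\Lambda_{r'})]$ and $a(r)\defeq E[\Phi(\Lambda_r)]$. By Lemma \ref{lem:reversal}, both are nondecreasing in $r$, and $a(0)>0$ by transience. Suppose that $a(r)$ has a finite limit $a$, and fix $\eta\in(0,1)$. We can choose successively $r_1<\cdots<r_5$, far apart, so that $|a(r_i,r_j)-a|\leq\eta$ for all $i<j$. By transience we can also ensure that, for $i=2,3$, the walkers emitted by $\Lambda_{r_1}$ that return to $\Lambda_{r_i}$ after reaching $\partial\Lambda_{r_{i+1}}$ have mean flux at most $\eta$.

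Write $C_i\defeq\partial\Lambda_{r_i}$. Let $\Gamma$ be the family of excursions from $C_1$ to $C_4$, and $\Gamma'$ that of excursions from $C_5$ to $C_2$, in the corresponding annuli. We bound the left-hand side of \eqref{eq:disjoint} from above and from below.

Let $f(x)$ be the probability of reaching $C_5$ before $C_1$ from $x$. Let $\Gamma_0$ consist of the paths of $\Gamma$ along which $f>1/2$ from the first visit to $C_2$ on. Let $\Gamma'_0$ consist of the paths of $\Gamma'$ along which $f<1/2$ from the first visit to $C_4$ on. A common site would lie between $C_2$ and $C_4$, so these two families do not meet.

Set $F\defeq\Phi(\Lambda_{r_1},\Lambda_{r_2})$ and $F'\defeq\cPhi(\Lambda_{r_4},\Lambda_{r_5})$. These variables are independent, and have bounded second moments by \eqref{eq:var}. A walker that visits $\{f\leq1/2\}$ returns to $C_1$ before $C_5$ with probability at least $1/2$. Hence $U\defeq F-W(\Gamma_0)$ satisfies
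\[
0\leq U\leq2\big(F-\Phi(\Lambda_{r_1},\Lambda_{r_5})\big),\qquad E[U]\leq4\eta.
\]
As $U\leq F$, we get $E[UF']^2\leq E[U]\,E[F]\,E[F'^2]\leq C\eta$. The same applies to $F'-W(\Gamma'_0)$. Thus $E[W(\Gamma_0)W(\Gamma'_0)]\geq a^2-C\sqrt\eta$, and the left-hand side of \eqref{eq:disjoint} is at most $C\sqrt\eta$.

Now fix $z\in C_3$. By Lemma \ref{lem:reversal}, the excursions of the annulus between $C_1$ and $C_5$ that visit $z$ have the same mean flux as the excursions from $z$ to $C_1\cup C_5$, which is at least $a(0)$. Those with both ends on the same side contribute at most
\[
\big(a(r_1,r_3)-a(r_1,r_5)\big)+\big(a(r_3,r_5)-a(r_1,r_5)\big)\leq4\eta.
\]
By reversal, the outward ones and the inward ones each contribute at least $a(0)/2-2\eta$. The outward ones that visit $z$ after $C_4$ contribute at most $\eta$. So do, by reversal, the inward ones that visit $z$ after $C_2$. In each of $\Gamma$ and $\Gamma'$, the paths through $z$ therefore have mean flux at least $a(0)/2-3\eta$. For small $\eta$ this gives $(a(0)/2-3\eta)^2\leq C\sqrt\eta$, a contradiction.

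Finally, if $B=[-w,w]\times[-h,h]$ contains $\Lambda_r$, then $a(r)\leq E[\cPhi(B,2B)]\leq C(w\sigma_h+h\sigma'_w)$. The last two claims follow from this and \eqref{eq:balance}.
\end{proof}

\section{A hitting estimate at regular scales}\label{sec:hitting}

For an integer $R\geq2$, let $\cH_k(R)$ be the following event: for every path $\pi$ from $B_k$ to $\partial(RB_k)$ and every $x\in B_k$,
\[
P_{x,\omega}\big(X\text{ hits }\pi\text{ no later than }\partial(RB_k)\big)\geq1/R.
\]
This event increases with $R$.

\begin{proposition}\label{prop:hitting}
There exists $R$ such that $P(\cH_k(R))\geq1-R\ee^{-K_k/R}$ for every large $4$-regular scale $k$.
\end{proposition}

By monotonicity in $R$, it suffices to show that any sequence of $4$-regular scales tending to infinity has a subsequence along which the bound holds for some $R$. We fix such a sequence, extract subsequences freely, and drop the index $k$. Regularity gives $\sigma_{\delta h}\leq C(\delta)\sigma_h$ for each $\delta>0$. In this section $\eta\defeq1/1000$.

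We first show that wide crossings are often slanted. We then exhibit a few shapes that the walk is able to follow, and assemble them into a circuit.

\subsection{Wide crossings are slanted}

Let $m_n$ be a median of $\ext$ under $Q_n$, and let $\Delta$ be the abscissa of the endpoint of a crossing.

\begin{lemma}\label{lem:slant}
If $m_n\sigma_n$ is large enough, then $Q_n(|\Delta|\geq m_n/30)\geq\eta$.
\end{lemma}

\begin{proof}
Suppose not. Let $\ell\defeq\lfloor m_n/100\rfloor$, $I\defeq[0,\ell]$ and $I'\defeq[10\ell,11\ell]$. Let $g(z)$ be the probability that the walk from $z$, conditioned to leave the strip at the top, does so to the right of $11\ell/2$. Let $\Gamma_0$ be the family of crossings from $I$ along which $g<1/2$, and $\Gamma'_0$ the family of crossings from $I'$ along which $g\geq1/2$. These families do not meet.

By the Markov property, the flux of the crossings from $I$ that are not in $\Gamma_0$ is at most twice the flux of those that end to the right of $11\ell/2$. The latter has mean at most $\eta\sigma_n|I|$. By \eqref{eq:var}, $W(\Gamma_0)\geq(1-3\eta)\sigma_n|I|$ with probability close to one, and likewise for $\Gamma'_0$.

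Let $\gamma,\gamma'$ be independent with law $Q_n$. By \eqref{eq:disjoint}, if we translate them to uniform starting points in $I$ and $I'$, they meet with probability at most $7\eta$. At least half of the pairs of starting points are at even distance. So there is an integer $0<m\leq11\ell/2$ such that $\gamma$ meets $\gamma''\defeq\gamma'+(2m,0)$ with probability $q\leq14\eta$.

Say that a point $z$ of $\R\times[0,n]$ is \emph{left of} a crossing if it is not in the unbounded component on the right of its complement. Define \emph{right of} symmetrically. When $\gamma$ and $\gamma''$ are disjoint, every point of $\gamma$ is left of $\gamma''$, and no point is both left of $\gamma$ and right of $\gamma''$.

If $z$ is in column $m$, the events ``$z$ is left of $\gamma$'' and ``$z$ is right of $\gamma''$'' are independent, and have the same probability by reflection. This probability is thus at most $\sqrt q$. By translation, a given point of column $3m$ is left of $\gamma''$ with probability at most $\sqrt q$. Applying this to the first site of $\gamma$ in column $3m$, we see that $\gamma$ reaches that column with probability at most $q+\sqrt q$. Hence $Q_n(\ext\geq3m)\leq2(q+\sqrt q)<1/2$. This is absurd, since $3m\leq m_n$.
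\end{proof}

\subsection{Feasible moves}

A \emph{move} is a set of paths contained in a fixed multiple $O$ of $B$. It is \emph{feasible} if w.o.p.\ there is a site $x$ such that, with $P_{x,\omega}$-probability at least $c$, the walk runs through one of these paths before it leaves $O$. Reflections of a feasible move, and its translates by vectors in a fixed multiple of $B$, are feasible.

We produce feasible moves as follows. Fix $\delta>0$ and let $\delta h<n\leq h$. Let $\Gamma$ be the family of crossings of height $n$ that start from a given interval of length at most $w$ and stay in a given rectangle of $O$. We allow further conditions on their endpoint and on their last site in row $\delta h$. Suppose that $\bW(\Gamma)\geq cK$. By \eqref{eq:conc}, w.o.p.\ $W(\Gamma)\geq cK/2$, while the flux from the interval to row $\delta h$ is at most $CK$. By the Markov property at the first visit to this row, the parts of the paths of $\Gamma$ that follow this visit form a feasible move. The walk from $x$ even performs this move from time $0$.

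\begin{lemma}\label{lem:moves}
Along a subsequence, one of the following holds.
\begin{itemize}
\item[(i)] For some $t>0$, it is feasible to climb by $h/32$ within a vertical band of width $tw/10$, and to advance by $tw$ within a horizontal band of height $3\eta h$.
\item[(ii)] It is feasible to climb by $3h/4$ within a vertical band of width $17w$. Moreover, for some $s>0$ and some $n=n_k\leq h/8$, it is feasible to cross the strip of height $n$ from an abscissa within $sw/100$ of $0$ to an abscissa within $sw/100$ of $sw$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m^*\defeq\min\{m_n:h/16\leq n\leq h/8\}$. We may assume that either $m^*/w\to0$, or $m^*\geq pw$ for some $p>0$.

\smallskip
\emph{Case $m^*/w\to0$.} For any fixed $t>0$, the above construction gives the first move of (i), with $\delta=1/32$ and $n$ realizing the minimum. Let $c_1=c_1(t)$ be its constant.

For $n\leq4tw$ we have $\lambda'(n)\geq\lambda(h)/(8t)$, while $\lambda(\eta h/8)\leq C\lambda(h)$. By Lemma \ref{lem:ext}, we can fix $t<1/8$ so small that, for these $n$, a horizontal crossing of width $n$ stays within vertical distance $\eta h$ of its start with $Q'_n$-probability at least $1/2$. Call such a crossing \emph{flat}, and let $\ell\defeq tw$. We claim that
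\begin{equation}\label{eq:doubling}
\sigma'_{4\ell}\geq\frac{\zeta}{40}\,\sigma'_{3\ell},\qquad\text{where }\zeta\defeq c_1/3.
\end{equation}
Suppose not. Let $f$ be the probability of leaving $\{0<x_1<4\ell\}$ on the right, and let $I$ be an interval of length $\eta h$ in column $0$. By \eqref{eq:balance} and \eqref{eq:conc}, the flat crossings from $I$ to column $3\ell$ have w.o.p.\ a flux at least $\sigma'_{3\ell}|I|/4$. The flux of the walkers from $I$ that visit $\{f\geq\zeta\}$ is at most $1/\zeta$ times the flux from $I$ to column $4\ell$. By Markov's inequality, it is at most $10\sigma'_{4\ell}|I|/\zeta$ with probability at least $9/10$. So with probability at least $4/5$ there is a flat path from $I$ to column $3\ell$ along which $f<\zeta$.

In the same way, with probability at least $4/5$ there is a flat path from column $4\ell$ to column $\ell$, starting from an interval $4\eta h$ higher, along which $f>1-\zeta$. Place the first move between columns $\ell$ and $3\ell$, across both paths. The walk then has probability at least $c_1$ of hitting the lower path and afterwards the upper one, without leaving the strip. By optional stopping this probability is at most $\zeta/(1-\zeta)<c_1$. This proves \eqref{eq:doubling}.

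By \eqref{eq:balance} and \eqref{eq:conc}, w.o.p.\ the crossings from $I$ to column $4\ell$ that stay in the band of height $3\eta h$ centered on $I$ have flux at least $\sigma'_{4\ell}|I|/4$, and the flux from $I$ to column $3\ell$ is at most $2\sigma'_{3\ell}|I|$. The Markov property at column $3\ell$ and \eqref{eq:doubling} give the second move of (i).

\smallskip
\emph{Case $m^*\geq pw$.} The first move of (ii) follows from \eqref{eq:ext}, with $n=h$, $L=8$ and $\delta=1/4$.

Since $\sigma_{h/16}\leq C\sigma_{h/8}$, for a small fixed $\delta$ there are $n$ and $n'=n+\delta h$ in $[h/16,h/8]$ such that $\sigma_{n'}\geq(1-\eta/4)\sigma_n$. Consider the crossings of height $n'$ from the origin that satisfy $\ext\leq16w/\eta$ and whose first site in row $n$ satisfies $|x_1|\geq pw/30$. Lemma \ref{lem:slant} applies because $m_n\sigma_n\geq pK$. Together with \eqref{eq:ext}, it shows that their mean flux is at least $\eta\sigma_n/2$.

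Reverse these crossings, reflect them, and translate them so that they again go upward from the origin. Their last site in row $\delta h$ and their endpoint are now at horizontal distance at least $pw/30$. By the pigeonhole principle, we can prescribe these two abscissas up to $10^{-4}pw$ and keep a mean flux at least $c\sigma_n$. Letting the starting point vary in an interval of length $10^{-4}pw$ gives a family with mean flux at least $cK$. The parts of these paths that follow the last visit to row $\delta h$ give the second move of (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:hitting}}

Let $(a,b)\defeq(tw/5,h/200)$ in case (i) and $(a,b)\defeq(20w,h/7)$ in case (ii). We work on the event that the moves of Lemma \ref{lem:moves} and their reflections can be performed, with probability at least $c$, at every position of a fine grid covering a large multiple of $B$. The number of positions is fixed, so this event holds w.o.p.

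Let $R$ be large, let $\pi$ be a path from $B$ to $\partial(RB)$, and let $f(x)$ be the probability in the definition of $\cH_k(R)$. This function is superharmonic in $(RB)^\circ$ and equals $1$ on $\pi$.

Suppose that $f\geq\theta$ on a set $\pi'$ that meets every path of one of our moves. The probability that the walk enters $\{f<c\theta/2\}$ and afterwards hits $\pi'$ before $\partial(RB)$ is at most $c/2$. Hence $f\geq c\theta/2$ along some path of the move, from its start until it meets $\pi'$. We say that this piece of path is \emph{grafted} on $\pi'$. We shall make a bounded number of grafts, so $f$ will be bounded below on all of them.

Call a path a \emph{post} if its bounding rectangle has height $b$ and width at most $a$. Call it a \emph{beam} if this rectangle has width $a$ and height at most $b$. The following operations take a bounded number of grafts.
\begin{itemize}
\item[(V)] To a beam, attach a path that stays in its columns and reaches distance $3b$ above it, or below it, as we choose.
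\item[(H)] To a post, attach a path that stays in its rows and reaches distance $3a$ to its right, or to its left, as we choose.
\end{itemize}
For (V), one graft suffices, since the first move climbs by at least $5b$ in a band narrower than $a$. The same is true of (H) in case (i).

For (H) in case (ii), the post contains a crossing of one of the strips of height $n$ of our grid. Say that its rightmost endpoint is the top one, with abscissa $q$. Any crossing from about $q+sw/2$ at the bottom to about $q-sw/2$ at the top meets it. A graft thus produces a crossing whose rightmost endpoint is the bottom one, at about $q+sw/2$. We repeat this with top and bottom exchanged, and so on, advancing by about $sw/2$ each time. Going to the left is symmetric.

The beginning of $\pi$ contains a post or a beam. The far end of the path given by (V) contains a post, and the far end of the path given by (H) contains a beam. So we can alternate the two operations. Each pair of operations displaces us horizontally by an amount in $[a,Ca]$ and vertically by an amount in $[b,Cb]$, with the two signs of our choice.

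We can therefore follow any polygonal line with horizontal and vertical sides, with an error in $C'B$, where $C'$ does not depend on the line. Choose a line that goes once around $10C'B$ and then crosses itself at a right angle, both strands extending far beyond the crossing. The grafts then contain a circuit around $B$, on which $f\geq c'$. Neither the grid nor $c'$ depends on $R$ or $\pi$. By the minimum principle, $f\geq c'$ on $B$, and $\cH_k(R)$ holds for $R$ large enough. \qed

\section{Extension to all scales}\label{sec:allscales}

Fix $R$ as in Proposition \ref{prop:hitting}. A harmonic function $f$ in $(RB_k)^\circ$ is at least $\max_{B_k}f$ along some path from $B_k$ to $\partial(RB_k)$. On $\cH_k(R)$ we thus have $\max_{B_k}f\leq R\min_{B_k}f$ when $f\geq0$ and, for every harmonic $f$,
\begin{equation}\label{eq:osc}
\operatorname{osc}_{B_k}f\leq(1-1/R)\operatorname{osc}_{RB_k}f.
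\end{equation}
These events can be chained. Let $z_0,\ldots,z_N$ be consecutive neighbours in the grid $w_k\Z\times h_k\Z$, at each of which the translate of $\cH_k(R)$ holds. Let $\pi$ be a path that meets $z_0+B_k$ and fits in no translate of $RB_k$. If $f\geq0$ is superharmonic in each $z_i+(RB_k)^\circ$, then by induction
\begin{equation}\label{eq:chain}
\min_{z_N+B_k}f\geq R^{-N-1}\min_\pi f.
\end{equation}

\subsection{Propagation of regularity}

By Proposition \ref{prop:capacity}, after exchanging the axes if necessary, we may assume that $h_k\sigma_{h_k}$ is unbounded. The sequence $h_k^2\sigma_{h_k}$ then has infinitely many records, which are $2$-regular scales.

\begin{proposition}\label{prop:all}
Every large scale is $2$-regular. Moreover $w_{k+1}/w_k\to2$ and $K_{k+1}/K_k\to1$.
\end{proposition}

\begin{proof}
\emph{Step 1: regular boxes are nested.} There is $m_0$ with the following property. For each fixed $m\geq m_0$, if $j$ and $j'=j+m$ are large and $4$-regular, then $RB_j\subset B_{j'}$.

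Indeed, suppose that $w_{j'}<Rw_j$. By \eqref{eq:chain} at scale $j$, the following holds with probability tending to one. From any site of the band $\{|x_1|\leq9w_{j'}\}$ with height in $[0,h_{j'}]$, the walk has probability at least $c$ of leaving the band before its height changes by more than $(R+1)h_j$. Here $c$ does not depend on $m$. The probability of climbing from row $h_{j'}/2$ to row $h_{j'}$ within the band is then at most $C\exp(-c2^m)$, whatever the starting point.

However, by \eqref{eq:ext} and \eqref{eq:conc}, w.o.p.\ the crossings of height $h_{j'}$ from $[0,w_{j'}]$ that stay in the band have flux at least $K_{j'}/4$. By regularity, w.o.p.\ the flux from this interval to row $h_{j'}/2$ is at most $40K_{j'}$. This is contradictory for large $m$.

\smallskip
\emph{Step 2: equicontinuity.} Let $k$ be $2$-regular. The $4$-regular scales are the weak records of $g_j\defeq\log_2\sigma_{h_j}+4j$. The increments of $g$ are at most $4$, and $g_j\leq g_k-2m$ for $j\leq k-m$. So at least $m/2$ scales of $(k-m,k]$ are $4$-regular.

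By Step 1 and \eqref{eq:osc}, for each $\delta>0$ there is therefore $m$ such that the following holds with probability tending to one along the $2$-regular scales. Every $f:B_{k-1}\to[0,1]$ that is harmonic in $B_{k-1}^\circ$ oscillates by at most $\delta$ on $B_{k-m}$.

\smallskip
\emph{Step 3: the series law.} In the strip $\{|x_2|<h_k\}$, let $f$ be the probability of exiting at the top. Let $\mu(y)$ be the flux of the walkers from the bottom row that first reach row $0$ at $y$. Define $\mu'(y)$ in the same way from the top row, and let $I$ be row $0$ of $B_{k-m}$. By translation and reflection invariance,
\[
2\sigma_{h_{k+1}}|I|=E\Big[\sum_{y\in I}\mu(y)f(y)+\sum_{y\in I}\mu'(y)(1-f(y))\Big].
\]
Both $\mu(I)$ and $\mu'(I)$ have mean $\sigma_{h_k}|I|\geq4^{-m}K_{k-m}$, which tends to infinity. By \eqref{eq:var}, their ratios to this mean tend to $1$ in $L^2$. With Step 2, the right-hand side is $(1+O(\delta)+o(1))\sigma_{h_k}|I|$.

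Thus $\sigma_{h_{k+1}}/\sigma_{h_k}\to1/2$ along the $2$-regular scales. In particular, if $k$ is large and $2$-regular, so is $k+1$. This proves the first claim.

The same computation applies to the strip $\{|x_1|<n\}$ for $w_{k-1}\leq n<w_k$, because $\sigma'_nh_{k-m}\geq2^{-m-1}K_k$. Hence $\sigma'_{2n}/\sigma'_n\to1/2$ as $n\to\infty$. It follows that
\[
\lambda'(2w_k)\leq(1+o(1))\lambda(h_{k+1})\leq(1+o(1))\lambda'(2w_k-2).
\]
Since $n\lambda'(n)$ is nonincreasing, $w_{k+1}\sim2w_k$, and then $K_{k+1}\sim K_k$.
\end{proof}

Thus $\cH_k(R)$ holds w.o.p.\ for all large $k$. Applying \eqref{eq:chain} at scale $k-m$, with $m$ large and fixed, gives the following.

\begin{corollary}\label{cor:harnack}
Let $O\subset\R^2$ be open and bounded, let $O'\subset O$ be compact and connected, and let $\delta>0$. Measure the two coordinates in units of $w_k$ and $h_k$. Then w.o.p.:
\begin{itemize}
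\item from any site of $O'$, the walk hits any given path of $O'$ with diameter at least $\delta$, before leaving $O$, with probability at least $c$;
\item every $f\geq0$ harmonic in $O$ satisfies $\max_{O'}f\leq C\min_{O'}f$.
\end{itemize}
\end{corollary}

\subsection{Resistances in series}

Let $T(j,k)\defeq\sum_{i=j}^k1/K_i$ and $F_k\defeq\cPhi(B_k,B_{k+1})$. We first check that
\begin{equation}\label{eq:F}
cK_k\leq F_k\leq CK_k\qquad\text{w.o.p.}
\end{equation}
The upper bound follows from \eqref{eq:conc}, since $E[F_k]\leq C(w_k\sigma_{h_k}+h_k\sigma'_{w_{k-1}})\leq CK_k$. For the lower bound, consider the walkers emitted by the top side of $B_{k+1}$ at abscissas in $[0,w_k]$. By \eqref{eq:ext} and \eqref{eq:conc}, w.o.p.\ a flux at least $cK_k$ of them descend by $h_{k-4}$ within $\{|x_1|\leq w_k+8w_{k-4}\}$. By Corollary \ref{cor:harnack}, they then reach $B_k$ before $\partial B_{k+1}$ with probability at least $c$.

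\begin{proposition}\label{prop:ohm}
We have $\sum_k1/K_k<\infty$. Moreover, for large $j$ and all $k>j$,
\begin{equation}\label{eq:ohm}
E[\Phi(B_j,B_k)]\geq c/T(j,k).
\end{equation}
\end{proposition}

\begin{proof}
Let $S\subset B_{k-1}$, $\Phi_k\defeq\Phi(S,B_k)$ and $\cPhi_k\defeq\cPhi(S,B_k)$. Let $f$ be the probability of hitting $S$ before $\partial B_{k+1}$. By the Markov property, both $(\Phi_k-\Phi_{k+1})/\Phi_k$ and $\cPhi_{k+1}/F_k$ are averages of $f$ over $\partial B_k$. Corollary \ref{cor:harnack} and \eqref{eq:F} give, w.o.p.\ and uniformly in $S$,
\begin{equation}\label{eq:increment}
c\,\Phi_k\cPhi_{k+1}/K_k\leq\Phi_k-\Phi_{k+1}\leq C\,\Phi_k\cPhi_{k+1}/K_k.
\end{equation}

Take $S=\{0\}$. By transience and Lemma \ref{lem:reversal}, there is $\delta>0$ such that each of $\Phi_k$ and $\cPhi_{k+1}$ exceeds $\delta$ with probability at least $9/10$. Hence $E[\Phi_k-\Phi_{k+1}]\geq c/K_k$ for large $k$, and the first claim follows by summation.

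Take $S=B_j$ and let $a_k\defeq E[\Phi_k]$. For large $j$ we have $a_k\geq1$ by Proposition \ref{prop:capacity}, so that $E[\Phi_k^2]=E[\cPhi_k^2]\leq2a_k^2$ by \eqref{eq:var}. By \eqref{eq:increment} and the Cauchy--Schwarz inequality,
\[
a_k-a_{k+1}\leq Ca_ka_{k+1}/K_k+Ca_k\ee^{-cK_k}\leq Ca_ka_{k+1}/K_k.
\]
Thus $1/a_{k+1}-1/a_k\leq C/K_k$. Since $a_{j+1}=E[F_j]\geq cK_j$, we obtain \eqref{eq:ohm}.
\end{proof}

\section{Diffusivity of the killed walk}\label{sec:killed}

Add to $\Z^2$ a cemetery $\dagger$, and join it to every site by two opposite edges of weight $\eps>0$, carrying independent Gamma variables. The walk on this graph, stopped at $\dagger$, is the walk in the environment $\omega$, killed at a random time. We mark its laws with a superscript $\eps$, and denote by $X_\dagger$ its last site in $\Z^2$. The weights are still symmetric, so Lemma \ref{lem:reversal}, \eqref{eq:var} and \eqref{eq:conc} hold on this graph, with the same proofs. Unless otherwise stated, excursions now go from $\dagger$ to $\dagger$.

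Let $u$ be one of the two coordinate functions, and define
\[
D_u(\eps)\defeq\eps\,\bE^\eps_0[u(X_\dagger)^2],\qquad\chi\defeq E^\eps_{0,\omega}[u(X_\dagger)].
\]
These are finite, since each new site kills the annealed walk with probability $\eps/(\bar\alpha+\eps)$.

\subsection{A differential inequality}

The next result does not use transience.

\begin{proposition}\label{prop:derivative}
For all $\eps>0$, we have $|D_u'(\eps)|\leq2E[\chi^2]$.
\end{proposition}

\begin{proof}
Write an excursion as $\gamma=(\dagger,z_0,\ldots,z_n,\dagger)$, and let $n_x$ be its number of visits to $x$. As in \eqref{eq:moments}, $\bW(\gamma)$ equals $\eps^2/\prod_x(\bar\alpha+\eps)_{n_x}$ times a factor that does not depend on $\eps$. Hence
\[
\partial_\eps\log\bW(\gamma)=\frac2\eps-\sum_x\tau_x(\gamma),\qquad\tau_x(\gamma)\defeq\sum_{0\leq i<n_x}\frac1{\bar\alpha+\eps+i}.
\]
The series $D_u(\eps)=\sum_{\gamma:z_0=0}\bW(\gamma)u(z_n)^2$ may be differentiated term by term, because $\bW(\gamma)/\eps^2$ is convex and decreasing in $\eps$.

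At a site that it has already visited $i$ times, the annealed walk is killed with probability $\eps/(\bar\alpha+\eps+i)$. Therefore
\[
\sum_{\gamma:z_0=0}\bW(\gamma)\sum_x\tau_x(\gamma)u(x)^2=\bE^\eps_0[u(X_\dagger)^2]=D_u(\eps)/\eps.
\]
By reversal and translation, the same holds with $u(z_n-x)$ in place of $u(x)$. Expanding $u(z_n)^2=(u(x)+u(z_n-x))^2$ and translating $x$ to the origin, we get
\begin{equation}\label{eq:derivative}
D_u'(\eps)=2\sum_\gamma\bW(\gamma)\tau_0(\gamma)u(z_0)u(z_n).
\end{equation}
This sum runs over all excursions and converges absolutely.

Now add a second pair of edges between $0$ and $\dagger$, with weight $\delta$, and write $W^\delta$ for the fluxes on the new graph. For an excursion of the old graph, $(\bW(\gamma)-\bW^\delta(\gamma))/\delta$ increases to $\bW(\gamma)\tau_0(\gamma)$ as $\delta\downarrow0$.

Let $Y$ be the flux of the excursions that start with the new edge and end with an old one. The $W^\delta$-weighted average of $u(z_n)$ over them is $\chi$, as one sees by cutting at the last visit to $0$. Let $\check Y$ be the flux of the excursions that start with an old edge and end with the new one, and let $\check\chi$ be the weighted average of $u(z_0)$ over them.

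The new walk is the old one with an additional killing at $0$. The Markov property at the time of this killing gives
\[
\sum_\gamma\big(W(\gamma)-W^\delta(\gamma)\big)u(z_0)u(z_n)=\check Y\check\chi\chi,
\]
where $\gamma$ runs over the excursions of the old graph. By Lemma \ref{lem:reversal}, $(\check Y,\check\chi,\chi)$ has the law of $(Y,\chi,\check\chi)$. Furthermore, $Y$ is at most the Gamma variable of the new edge from $\dagger$ to $0$, which has mean $\delta$ and is independent of $(\chi,\check\chi)$. Thus
\[
E|\check Y\check\chi\chi|=E|Y\chi\check\chi|\leq\delta E|\chi\check\chi|\leq\delta E[\chi^2].
\]
We divide by $\delta$, let $\delta\downarrow0$, and use \eqref{eq:derivative}.
\end{proof}

\subsection{The scale of the killing}

The following two lemmas show that a walk killed with $\eps$ of order $\lambda(h_k)$ lives at scale $k$. They are proved in the Appendix.

\begin{lemma}\label{lem:survival}
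For all $\eps>0$ and all large $i$,
\[
\bP^\eps_0(X\text{ is killed before reaching }\partial B_i)\leq C\eps/\lambda(h_i).
\]
\end{lemma}

By Corollary \ref{cor:harnack}, the walk without killing hits any given side of $B_{k+4}$ before $\partial B_{k+5}$ with $\bP_0$-probability at least some $c_0>0$. By Lemma \ref{lem:survival}, we can fix $\theta>0$ such that, for $\eps\leq\theta\lambda(h_k)$, the $\bP_0^\eps$-probability of being killed before $\partial B_{k+5}$ is at most $c_0/2$. In the rest of this section, $k$ is large and
\[
\eps_{k+1}\leq\eps\leq\eps_k,\qquad\text{where }\eps_k\defeq\theta\lambda(h_k).
\]
Note that $\eps_{k+1}/\eps_k\to1/4$. Let $L\defeq w_k$ if $u(x)=x_1$, and $L\defeq h_k$ if $u(x)=x_2$.

\begin{lemma}\label{lem:killing}
W.o.p., from every site of $B_k$ the walk is killed before $\partial B_{k+2}$ with probability at least $c$. Moreover, the variable
\[
\Xi\defeq L^2+\max_{x\in B_k}E^\eps_{x,\omega}[u(X_\dagger)^2]
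\]
satisfies $E[\Xi^2]\leq CL^4$.
\end{lemma}

The walk reaches any given side of $B_{k+4}$ alive with annealed probability at least $c_0/2$. W.o.p., the translates of the first event of Lemma \ref{lem:killing} hold at all the points of $w_k\Z\times h_k\Z$ in $B_{k+5}$. The walk is then killed near that side with probability at least $c$. Together with the bound on $\Xi$, this shows that
\begin{equation}\label{eq:D}
c\,\eps L^2\leq D_u(\eps)\leq C\eps L^2.
\end{equation}

\subsection{Fluctuations of the quenched mean}

Let $\ell_k\defeq\lceil C_0\log K_k\rceil$, where $C_0$ is a large constant. Proposition \ref{prop:all} gives $\ell_k=o(k)$. Set $T_k\defeq T(k-2\ell_k,k+4)$, so that $1/K_k\leq T_k$ and $T_k\to0$.

\begin{proposition}\label{prop:chi}
For $\eps_{k+1}\leq\eps\leq\eps_k$, we have $E[\chi^2]\leq CL^2T_k$.
\end{proposition}

\begin{proof}
Let $j\defeq k-2\ell_k$, $j'\defeq k-\ell_k$ and $H(x)\defeq E^\eps_{x,\omega}[u(X_\dagger)]$. We show that an average of $H$ over $B_j$ is small, and then that $H$ is almost constant on $B_j$.

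Let $\nu(x)$ be the flux of the excursions whose first site in $B_j$ is $x$. Let $|\nu|$ be the total mass of $\nu$ and $m\defeq E|\nu|$. By reversal, $m$ is finite, and is at least the mean flux of the walkers emitted by $B_j$ that are killed before returning to it. By Lemma \ref{lem:killing}, w.o.p.\ a walker on $\partial B_{k+4}$ is killed before hitting $B_j$ with probability at least $c$. Together with \eqref{eq:ohm} and \eqref{eq:conc}, this gives $m\geq c/T_k$.

The sum $\sum_x\nu(x)H(x)$ is the sum of $u(z_n)W(\gamma)$ over the excursions that visit $B_j$. It is centered by reflection. By \eqref{eq:var}, used twice, and Lemma \ref{lem:killing},
\begin{equation}\label{eq:average}
E\Big[\Big(\sum_x\nu(x)H(x)\Big)^2\Big]\leq E\big[|\nu|\,\Xi\big]\leq CmL^2.
\end{equation}

Let $p(x)$ be the quenched probability of being killed before $\partial B_{j'}$, starting from $x$. Let $H^0$ be the function that equals $H$ on $\partial B_{j'}$ and is harmonic in $B_{j'}^\circ$ for the walk without killing. Then $|H^0|\leq\sqrt\Xi$ and $|H-H^0|\leq2p\sqrt\Xi$ on $B_{j'}$.

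By reversal, the excursions whose last site is in $B_{j'}$ have mean flux $\eps|B_{j'}|\leq CK_k2^{-\ell_k}$. Using also Lemma \ref{lem:survival}, we get for large $C_0$
\begin{equation}\label{eq:p}
E\Big[\sum_x\nu(x)p(x)\Big]\leq CK_k^{-2},\qquad E[p(0)]\leq CK_k^{-2}.
\end{equation}

Let $G$ be the event that $|\nu|\geq m/2$ and that $\cH_i(R)$ holds for all $j\leq i\leq j'$. Then
\[
P(G^c)\leq\ee^{-cm}+C\sum_{i=j}^{j'}\ee^{-cK_i}\leq CT_k^2.
\]
On $G$, we can apply \eqref{eq:osc} at least $c\ell_k$ times. For large $C_0$, the oscillation of $H^0$ on $B_j$ is thus at most $C\sqrt\Xi/K_k$. Writing $\bar p\defeq\sum_x\nu(x)p(x)/|\nu|$, we have on $G$
\[
|\chi|=|H(0)|\leq\frac2m\Big|\sum_x\nu(x)H(x)\Big|+C\sqrt\Xi\Big(p(0)+\bar p+\frac1{K_k}\Big).
\]
By \eqref{eq:average}, the first term has second moment at most $CL^2/m$. Since $p(0),\bar p\leq1$, the Cauchy--Schwarz inequality and \eqref{eq:p} bound the second moment of the other term on $G$ by $CL^2/K_k$. Finally, $E[\chi^2;G^c]\leq E[\Xi;G^c]\leq CL^2T_k$.
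\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Assume that the chain is transient. Propositions \ref{prop:derivative} and \ref{prop:chi} and the lower bound in \eqref{eq:D} give, for large $k$,
\[
\Big|\frac{\dd\log D_u(\eps)}{\dd\log\eps}\Big|\leq CT_k,\qquad\eps_{k+1}\leq\eps\leq\eps_k.
\]
By \eqref{eq:D}, the product of the two diffusivities $D_u(\eps_n)$ is at least $c\,\eps_n^2w_n^2h_n^2\geq cK_n^2$. We integrate from $\eps_n$ to $\eps_{k_0}$, recalling that $\eps_k/\eps_{k+1}$ is bounded. For large $k_0$ and all $n\geq k_0$, we obtain
\[
\log K_n\leq C(k_0)+C_1\sum_{k=k_0}^nT_k,
\]
where $C_1$ does not depend on $k_0$.

Let $M_n\defeq\max_{k_0\leq k\leq n}\log K_k$. In the last sum, each term $1/K_i$ occurs at most $CM_n$ times, and only indices $i\geq k_0/2$ occur. Hence
\[
M_n\leq C(k_0)+C_2M_n\sum_{i\geq k_0/2}\frac1{K_i},
\]
with $C_2$ independent of $k_0$. By Proposition \ref{prop:ohm}, we can choose $k_0$ so that the coefficient of $M_n$ on the right is at most $1/2$. The sequence $(K_n)$ is then bounded, which contradicts Proposition \ref{prop:capacity}. The chain is therefore a.s.\ recurrent. \qed

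\section{Appendix}

\subsection{Proof of Lemma \ref{lem:survival}}

By Proposition \ref{prop:concave} and transience, $\log\Phi(\{0\})$ is a finite a.s.\ limit of variables with log-concave laws. Its law is therefore log-concave, and it has moments of all orders.

Run the walk in continuous time with jump rates $W_{xy}$, and let $t_x$ be the time it spends at $x$ before reaching $\partial B_i$. Killing occurs at $x$ at rate $W_{x\dagger}$. Integrating over these rates, the probability that we want to bound is
\[
1-\bE_0\Big[\prod_x(1+t_x)^{-\eps}\Big]\leq\eps\sum_{x\in B_i}\bE_0[\log(1+t_x)].
\]
Given that $x$ is hit, $t_x$ has quenched mean at most $1/\Phi(\{x\})$. Let $q(x)$ be the probability of hitting $0$ before $\partial B_{i+2}$ from $x$. By Jensen's inequality, translation invariance and the Cauchy--Schwarz inequality, $\bE_0[\log(1+t_x)]\leq C\|q(-x)\|_2$.

Let $l\leq i$ be large and $x\notin B_l$. By Corollary \ref{cor:harnack}, outside an event of probability $C\ee^{-cK_l}$,
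\[
q(x)\leq\max_{\partial B_l}q\leq C\,\frac{\cPhi(\{0\},B_{i+2})}{\cPhi(B_l,B_{i+2})}.
\]
The numerator is bounded in $L^2$, by Lemma \ref{lem:reversal}. By \eqref{eq:ohm} and \eqref{eq:conc}, the denominator is at least $c/T(l,i+2)$ outside an event of probability $\ee^{-c/T(l,i+2)}$. So $\|q(x)\|_2\leq CT(l,i+2)$. Both $|B_l|$ and $1/\lambda(h_l)$ grow geometrically, and $|B_l|/K_l\leq C/\lambda(h_l)$. Hence
\[
\sum_{x\in B_i}\|q(x)\|_2\leq C+C\sum_{l\leq i}|B_{l+1}|\,T(l,i+2)\leq C\sum_{l\leq i+2}\frac{|B_l|}{K_l}\leq\frac C{\lambda(h_i)}.
\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:killing}}

Consider the excursions of $B_{k+2}^\circ$ that start at $\dagger$, enter through $B_k$, and end on $\partial B_{k+2}$. By the choice of $\theta$, their mean flux is at least $\eps|B_k|/2\geq cK_k$. By reversal and \eqref{eq:conc}, w.o.p.\ the walkers emitted by $\partial B_{k+2}$ and killed in $B_k$ have flux at least $cK_k$. By \eqref{eq:F}, w.o.p.\ those that reach $B_{k+1}$ have flux at most $CK_k$.

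Let $f(x)$ be the probability of being killed before $\partial B_{k+2}$ when only the sites of $B_k$ are allowed to kill. We have just shown that $f\geq c$ at some site of $\partial B_{k+1}$. The function $f$ is superharmonic in $B_{k+2}^\circ$ and harmonic there outside $B_k$. Corollary \ref{cor:harnack} gives $f\geq c$ on $\partial B_{k+1}$, and the minimum principle gives the first claim.

Call $z\in w_k\Z\times h_k\Z$ \emph{absorbing} if the translate by $z$ of this first claim holds. These events have a finite range of dependence on the grid, and their probability tends to one. By a union bound, for large $k$, the probability that some self-avoiding grid path of $n$ steps from the origin contains fewer than $n/2$ absorbing points is at most $\ee^{-n}$. Let $N$ be the largest $n$ for which this happens, with $N=0$ if there is none.

If $n>N$, a walk from $B_k$ to $\partial((n+2)B_k)$ visits at least $n/2$ boxes $z+B_k$ with $z$ absorbing. Apply the Markov property when the walk enters such a box, then at its first entrance into such a box after it has reached $z+\partial B_{k+2}$, and so on. There are at least $cn$ trials, so the walk survives with probability at most $C\ee^{-cn}$. Hence $\Xi\leq CL^2(1+N)^2$, and $N$ has an exponential tail. \qed

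\end{document}
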